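# On Steady Gas Fingers in Capillary Tubes: The Landau–Levich–Bretherton Law

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gas that slowly displaces a viscous liquid from a tube leaves a film on the wall. Formal matching arguments due to Landau and Levich (1942) and Bretherton (1961) predict that its thickness is proportional to the power $2/3$ of the speed. We prove this law, with the predicted constant and an error bound, for the three-dimensional stationary Navier–Stokes equations with a free capillary surface. Steady fingers exist at every sufficiently small speed, for arbitrary Bond and Laplace numbers. For a given film thickness they are unique in an explicit class. Without gravity we also obtain Bretherton's formula for the pressure drop.

## 1. Introduction

Let $\{r<R\}\subset\mathbb R^3$ be a vertical tube, with cylindrical coordinates $(r,z)$. A gas at pressure zero occupies the region above the surface
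$$\Gamma=\{z=\zeta(r):\ 0\le r<R-h_\infty\},\qquad \zeta(0)=0,\quad \zeta(r)\to\infty\ \text{ as } r\to R-h_\infty .$$
A liquid fills the remaining part $\Omega$. Thus $h_\infty>0$ is the thickness of the film left on the wall.

Let $u$ be the velocity, $\pi$ the pressure, $\nu$ the outer normal of $\Omega$, and $\kappa=-\operatorname{div}_\Gamma\nu$. If the gas advances downwards with speed $U$, the equations in the moving frame are
$$
\begin{aligned}
\rho\,u\cdot\nabla u-\mu\Delta u+\nabla\pi=-\rho\,\mathsf g\,e_z,\quad \operatorname{div}u&=0&&\text{in }\Omega,\\
u&=Ue_z&&\text{on }r=R,\\
u\cdot\nu=0,\quad (2\mu Du-\pi I)\nu&=\sigma\kappa\nu&&\text{on }\Gamma,\\
u&\to u_\infty&&\text{as }z\to\infty .
\end{aligned}\tag{1.1}
$$
Here $Du$ is the symmetric gradient, and $\rho,\mathsf g\ge0$ and $\mu,\sigma>0$ are density, gravity, viscosity and surface tension. The field $u_\infty$ is the vertical flow that solves the first three lines in the annulus $R-h_\infty<r<R$.

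We call a field *symmetric* if it is axisymmetric without swirl. A *finger* is a symmetric classical solution of (1.1) with $u$ and $\nabla u$ bounded. The capillary, Bond and Laplace numbers are
$$\mathrm{Ca}=\mu U/\sigma,\qquad \mathrm{Bo}=\rho\mathsf gR^2/\sigma,\qquad \mathrm{La}=\rho\sigma R/\mu^2 .$$

For small $\mathrm{Ca}$ one expects a static meniscus, joined to the film by a rescaled copy of the increasing solution of
$$H'''=(H-1)/H^3,\qquad H(-\infty)=1. \tag{1.2}$$
Put $P=H''(\infty)$; numerically, $P\approx0.643$. Let $k/R$ be the meridian curvature of the static meniscus where it touches the wall. Matching the two curvatures gives
$$h_\infty\sim \frac{P}{k}\,R\,(3\,\mathrm{Ca})^{2/3}. \tag{1.3}$$
For $\mathrm{Bo}=0$ one has $k=1$, and (1.3) is Bretherton's law $h_\infty\sim1.34\,R\,\mathrm{Ca}^{2/3}$ [2]. As $\mathrm{Bo}\to\infty$ one has $k\sim\sqrt{2\mathrm{Bo}}$. The right side then becomes $0.946\sqrt{\sigma/\rho\mathsf g}\;\mathrm{Ca}^{2/3}$, the coating law of Landau and Levich [9] and Derjaguin [4].

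The formal expansions were systematized by Wilson [18] and by Park and Homsy [11], and fingers were computed by Reinelt and Saffman [14]. Third-order equations of the type (1.2) have been studied rigorously; see Troy [17]. Günther and Prokert [7] justified the thin-film equation for Stokes flow in a layer that is thin everywhere. Stationary free boundary problems with contact lines or noncompact surfaces were solved by Pukhnachev and Solonnikov [13], Nazarov and Pileckas [10], and Friedman and Velázquez [6]. These results do not cover a meniscus of fixed size attached to a film of unknown and vanishing thickness. To our knowledge, neither the existence of fingers nor (1.3) has been proved before, even for Stokes flow.

This paper proves both, with relative error $O(\mathrm{Ca}^{1/3})$ in (1.3). We adapt the scheme that Prüss, Shibata, Shimizu and Simonett [12] use for flows with phase transitions. They map to a fixed domain, observe that the principal part is triangular (an interface problem followed by a Stokes problem), and conclude by contraction in spaces of optimal regularity.

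In (1.1) the viscous stress changes the curvature by an amount of order one, however small $\mathrm{Ca}$ is. It therefore cannot be treated as a perturbation, as it is in the classical stationary iteration [13]. A triangular structure appears once the lubrication pressure is made part of the interface equation. We write that equation for the slope as a function of $r$. Its leading part is then homogeneous of degree $-1/2$, and so contracts Hilbert's projective metric. This use of homogeneity is classical; see Bushell [3].

Section 2 contains the scaled model, and Section 3 the two limiting profiles. Section 4 introduces the admissible surfaces and the maps between them. Linear estimates that are uniform in the film thickness follow in Section 5. The main result is stated in Section 6. Existence and uniqueness are proved in Section 7, and the asymptotic formulas in Section 8.

## 2. The Model

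**Scaling.** We measure length in units of $R-h_\infty$ and velocity in units of $U$, and absorb gravity into the pressure. Put
$$d=\frac{h_\infty}{R-h_\infty},\qquad b=1+d,\qquad \mathrm{Re}=\frac{\mathrm{La}\,\mathrm{Ca}}b .$$
The finger now has radius $1$ and the tube has radius $b$. With $T=2Du-pI$, problem (1.1) splits into the flow problem
$$
\begin{aligned}
\mathrm{Re}\,u\cdot\nabla u-\operatorname{div}T=0,\quad\operatorname{div}u&=0&&\text{in }\Omega,\\
u&=e_z&&\text{on }r=b,\\
u\cdot\nu=0,\quad (T\nu)_{\tan}&=0&&\text{on }\Gamma,
\end{aligned}\tag{2.1}
$$
and the condition $\kappa=b^{-2}\mathrm{Bo}\,\zeta+\mathrm{Ca}\,\Sigma$, where $\Sigma=\nu\cdot T\nu$.

**The interface equation.** On $\Gamma$, primes denote $d/dr$. Set
$$\omega=\frac{\zeta'}{\sqrt{1+\zeta'^2}},\qquad \phi(\omega)=\frac{\omega}{\sqrt{1-\omega^2}},\qquad \mathcal L\omega=\omega''+(\omega/r)' .$$
Then $\zeta'=\phi(\omega)$ and $\kappa=\omega'+\omega/r$. Since (2.1) leaves a constant in $p$ free, the normal stress condition is equivalent to
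$$\mathcal L\omega=b^{-2}\mathrm{Bo}\,\phi(\omega)+\mathrm{Ca}\,\Sigma',\qquad 0<r<1. \tag{2.2}$$
We look for solutions with
$$\omega(0)=0,\qquad\omega(1)=1,\qquad\omega'(1)=0. \tag{2.3}$$
Throughout,
$$x=1-r,\qquad h=x+d,\qquad g=1-\omega,$$
so $h$ is the gap between $\Gamma$ and the wall. Functions on $\Gamma$ are also regarded as functions of $x$.

If $\omega(0)=0$, then
$$(\omega/r)'=r^{-3}\int_0^r\varrho^2\mathcal L\omega\,d\varrho. \tag{2.4}$$
The solution of $-\mathcal Ly=S$, $y(0)=y(1)=0$, is
$$\mathcal GS(r)=\frac{1-r^2}{2r}\int_0^r\varrho^2S\,d\varrho+\frac r2\int_r^1(1-\varrho^2)S\,d\varrho .$$
In the variable $x$ this gives
$$|\mathcal GS|\le r\int_0^1\min(x,\bar x)|S|\,d\bar x,\qquad |(\mathcal GS)'|\le\int_0^x\bar x|S|\,d\bar x+\int_x^1|S|\,d\bar x. \tag{2.5}$$

**Parallel flows.** For $d\le h\le3/4$ define
$$w_1(r,h)=\int_r^b\frac{\varrho^2-(b-h)^2}{2\varrho}\,d\varrho,\qquad m(h)=\int_{b-h}^bw_1\,r\,dr,\qquad A(h)=h\Big(b-\frac h2\Big).$$
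Substituting $\hat r=(b-r)/h$ shows that $w_1/h^2$ is smooth in $(\hat r,h,d)$. It also shows that $3m(h)/h^3$ is smooth and positive in $(h,d)$, with value $1$ at the origin.

The vertical flow with profile $w$ and pressure gradient $\partial_zp=-G$, where
$$w=1+G(h)\,w_1,\qquad G(h)=\frac{Q-A(h)}{m(h)},$$
solves (2.1) in the annulus $b-h<r<b$. Its flux is $\int w\,r\,dr=Q$.

The uniform film satisfies $b^{-2}\mathrm{Bo}+\mathrm{Ca}\,G(d)=0$. Hence every finger has flux
$$Q=A(d)-\frac{\mathrm{Bo}\;m(d)}{b^2\,\mathrm{Ca}}. \tag{2.6}$$
For this value of $Q$,
$$b^{-2}\mathrm{Bo}+\mathrm{Ca}\,G(h)=b^{-2}\mathrm{Bo}\Big(1-\frac{m(d)}{m(h)}\Big)-\mathrm{Ca}\,\frac{x(1-x/2)}{m(h)} . \tag{2.7}$$

From now on $\mathrm{Bo}$ and $\mathrm{La}$ are fixed. Constants may depend on them but never on $d$. The symbol $\simeq$ denotes two-sided bounds with such constants.

## 3. Equilibria and the Transition Profile

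The static meniscus is classical [5]. We derive the properties that we need.

**Lemma 3.1.** *The problem $\mathcal L\omega_0=\mathrm{Bo}\,\phi(\omega_0)$, $\omega_0(0)=0$, $\omega_0(1)=1$, has a unique solution with $0\le\omega_0\le r$. It belongs to $C^1[0,1]$ and is smooth for $r<1$. With $k=\omega_0'(1)$ and $g_0=1-\omega_0$,*
$$\omega_0'(0)>0,\qquad \omega_0\ge\omega_0'(0)\,r,\qquad x\le g_0\le(k+1)x,\qquad g_0=kx+O(x^{3/2}).$$
*Moreover $k\ge1$, with equality for $\mathrm{Bo}=0$, and $k^2-1\le2\mathrm{Bo}\le k^2+2k+2$.*

*Proof.* For $y=\omega_0/r$ the equation reads $\Delta y=\mathrm{Bo}\,y(1-r^2y^2)^{-1/2}$ in the unit ball of $\mathbb R^4$. The right side is nondecreasing in $y$, which gives comparison and uniqueness. For a boundary value $a\in(0,1)$ there is a positive radial solution between the subsolution $0$ and the supersolution $a$. It increases with $a$.

Since $\phi(r)\le x^{-1/2}$, dominated convergence as $a\uparrow1$ gives a solution of $\omega_0=r-\mathrm{Bo}\,\mathcal G\phi(\omega_0)$. It satisfies $\omega_0''=O(x^{-1/2})$. By (2.4), $\omega_0/r$ is nondecreasing. So is the curvature $\omega_0'+\omega_0/r$, and hence $0<\omega_0'\le k+1$. The pointwise bounds follow.

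Multiplying the equation by $\omega_0'$ and integrating gives
$$\tfrac12\big(k^2-\omega_0'(0)^2\big)+\int_0^1\omega_0'\,(\omega_0/r)'\,dr=\mathrm{Bo}.$$
The integral lies in $[0,k+1]$ and $\omega_0'(0)\le1$. This proves the last claim. ∎

For the transition region, define
$$(\mathcal KY)(X)=\int_0^X\frac{(X-s)\,s}{(1+s)^3\sqrt{2Y(s)}}\,ds,\qquad X>0 .$$

**Lemma 3.2.** *Among continuous functions $Y\simeq X^2/(1+X)$, the map $\mathcal K$ has exactly one fixed point. It satisfies $Y''\simeq(1+X)^{-5/2}$.*

*Proof.* In this class the integrand is comparable to $(X-s)(1+s)^{-5/2}$, so $\mathcal K$ preserves the class. The class is complete for the metric $\sup|\log(Y_1/Y_2)|$, in which $\mathcal K$ has Lipschitz constant $1/2$. ∎

From now on $Y$ is this fixed point. The nonconstant solutions of $H'=\sqrt{2Y(H-1)}$ solve (1.2), with $H''=Y'(H-1)$. The two constants in our result are
$$P=\int_0^\infty Y''\,dX=H''(\infty),\qquad P_1=\int_0^\infty(1+X)Y''\,dX=\big(HH''-\tfrac12H'^2\big)(\infty).$$

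## 4. Transformation to a Fixed Domain

Fix $\alpha=1/2$ and put $\ell=x\sqrt h$. For a positive weight $V$ on $(0,1]$ let
$$|F|_V=\sup_x\frac1{V(x)}\Big(|F(x)|+\ell(x)^\alpha\sup_{0<|\bar x-x|\le\ell(x)/4}\frac{|F(\bar x)-F(x)|}{|\bar x-x|^\alpha}\Big).$$
Our weights are sums of products of powers of $x,h,d$. For these, $|F|+x|F'|\le V$ implies $|F|_V\le C$. The basic weight is
$$W=d^{3/2}h^{-5/2}+h^{-1/2}.$$
It satisfies
$$hW\le C,\qquad\int_0^xW\le Cx/h,\qquad d\,h^{-3/2}\le d^{1/4}W. \tag{4.1}$$

**Definition 4.1.** Let $K\ge2$. A profile $\omega\in C^1[0,1]\cap C^2[0,1)$ is *$K$-admissible* if (2.3) holds, $\mathcal L\omega$ vanishes at $r=0$, and
$$\omega\ge r/K,\qquad K^{-1}\le hg/x^2\le K,\qquad|\mathcal L\omega|_W\le K .$$

The middle condition says that the gap opens exponentially at first and then like a parabola. The admissible profiles form a convex set, complete for the distance $|\mathcal L(\omega_1-\omega_2)|_W$. Unless stated otherwise, constants may now depend on $K$, and $d$ is small depending on $K$.

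We record bounds and Lipschitz bounds together. If $F$ depends on $\omega$ and on some real parameters, then
$$F=\mathcal O(V)\quad\text{means}\quad |F|_V\le C\ \text{ and }\ |F_1-F_2|_V\le C\varepsilon .$$
Here $\varepsilon$ is $|\mathcal L(\omega_1-\omega_2)|_W$ plus the distance between the parameters. This notation respects products, and compositions with smooth functions on compact ranges. By convexity it suffices to check the Lipschitz bound for small $\varepsilon$. The ordinary symbol $O$ denotes a pointwise bound.

From (2.4) and (4.1),
$$(\omega/r)'=\mathcal O(1),\quad g''=\mathcal O(W),\quad g'=\mathcal O(x/h),\quad g=\mathcal O(x^2/h). \tag{4.2}$$
The pointwise bounds in (4.2) hold with an absolute constant times $K$.

**Geometry.** In the unit disc, $\Delta(\omega e_r)=(\mathcal L\omega)e_r$, and the right side is Hölder continuous at the origin. By interior Schauder estimates, $\zeta$ is bounded in $C^{3+\alpha}$ on the disc $r\le7/8$, and depends Lipschitz continuously on $\omega$ in that norm.

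For $z\ge z_1:=\zeta(1/2)$ we regard $x$ and $h$ as functions of $z$. Then $h_z=-1/\phi(\omega)$ and $h_{zz}=\omega'/\omega^3$. With $\theta=x/\sqrt h$, (4.2) gives
$$-h_z\simeq\theta,\qquad J:=(h_z,\ hh_{zz},\ h^2h_{zzz})=\mathcal O(\theta). \tag{4.3}$$
In particular, $x$ decays exponentially in $z$. A displacement of order $h$ in $z$ corresponds to one of order $h\theta=\ell$ in $x$.

Define the local length $\lambda(z)=h(\max(z,z_1))$ and the coordinate $\xi=\int_{z_1}^zdz/\lambda$. For $z<z_1$ put $\theta=\theta(z_1)e^{\gamma\xi/2}$, where $\gamma>0$ is chosen in Section 5. Then
$$\theta(\xi)\le Ce^{\gamma|\xi-\bar\xi|/2}\,\theta(\bar\xi). \tag{4.4}$$
Indeed, for $z>z_1$ we have $|\partial_\xi\log\theta|\le C\sqrt h$. This is at most $\gamma/2$ outside a $\xi$-interval of bounded length.

Consider balls centered in $\overline\Omega$ whose radius is a small fixed multiple of $\lambda$. Each meets at most one boundary component. After rescaling to unit size, that component is bounded in $C^{3+\alpha}$. We write $\|v\|_{j,V}$ for the supremum over these balls of $V^{-1}$ times the rescaled $C^{j+\alpha}$-norm of $v$. The same notation is used on $\Gamma$.

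**The direct mapping.** Fix a smooth cutoff $\chi(x)\in[0,1]$, equal to $1$ for $x\le1/4$ and to $0$ for $x\ge1/2$. We regard it as a function of $z$ that vanishes for $z\le z_1$. Let $\chi_0(r,z)$ be a cutoff supported in $\{r<7/8,\ z>-1/2\}$ and equal to $1$ on $\{r\le3/4,\ z\ge0\}$.

Given two admissible profiles, put $\hat\zeta=\zeta_2-\zeta_1$ and define, on $\Omega_1$,
$$\Xi(r,z)=\big(r,\ z+\chi\,\hat\zeta(\zeta_1^{-1}(z))+(1-\chi)\chi_0\,\hat\zeta(r)\big).$$

**Lemma 4.2.** *For small $\varepsilon$, the map $\Xi$ is a diffeomorphism of $\overline\Omega_1$ onto $\overline\Omega_2$ with $\|\nabla\Xi-I\|_{2,1}\le C\varepsilon$. It preserves $r$, and it preserves $x(z)$ where $x\le1/4$. It is the identity for $z\le-1$.*

*Proof.* Where $x\le1/4$, the second component is $\zeta_2\circ\zeta_1^{-1}(z)$, with derivative $\phi(\omega_2)/\phi(\omega_1)$. By (4.2), $|x^j\partial_x^j(g_1/g_2-1)|_1\le C\varepsilon$ for $j\le2$. Since $h\partial_z=hh_z\partial_x$ and $|hh_z|\le Cx$, the estimate follows there from (4.3). Elsewhere it follows from the $C^{3+\alpha}$-bound on $\hat\zeta$.

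Finally, $\Xi$ is increasing on vertical lines, maps $\Gamma_1$ to $\Gamma_2$, and preserves the wall. ∎

## 5. The Linear Problem

There are two linear problems. The first is the Stokes system
$$
\begin{aligned}
-\Delta v+\nabla q=\mathbf f,\quad\operatorname{div}v&=0&&\text{in }\Omega,\\
v&=0&&\text{on }r=b,\\
v\cdot\nu=0,\quad(2Dv\,\nu)_{\tan}&=\mathbf j&&\text{on }\Gamma,
\end{aligned}\tag{5.1}
$$
with symmetric data and tangential $\mathbf j$.

We use the standard local regularity theorem [1, 16]. Suppose the boundary in a unit ball is of class $C^{3+\alpha}$ and carries one of these two sets of conditions. Then a weak solution satisfies, on the concentric ball of half the radius,
$$|v|_{C^{2+\alpha}}+|\nabla q|_{C^\alpha}\le C\big(|\mathbf f|_{C^\alpha}+|\mathbf j|_{C^{1+\alpha}}+|v|_{H^1}\big), \tag{5.2}$$
where the right side is taken over the unit ball.

**Proposition 5.1.** *There is $\gamma=\gamma(K)>0$ such that, for every $K$-admissible profile, (5.1) has a symmetric solution with zero flux and*
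$$\|v\|_{2,\theta}+\|\nabla q\|_{0,\theta/\lambda^2}\le C\big(\|\mathbf f\|_{0,\theta/\lambda^2}+\|\mathbf j\|_{1,\theta/\lambda}\big), \tag{5.3}$$
*whenever the right side is finite. Moreover, let $\eta=\exp(-\gamma\sqrt{1+(\xi-\xi_0)^2})$ with $\xi_0\in\mathbb R$. Every symmetric solution with zero flux, and with bounded or square integrable gradient, satisfies*
$$|\eta\nabla v|_{L_2(\Omega)}\le C\big(|\eta\lambda\mathbf f|_{L_2(\Omega)}+|\eta\lambda^{1/2}\mathbf j|_{L_2(\Gamma)}\big). \tag{5.4}$$

*Proof.* We use a Saint-Venant argument; compare [8]. Divide $\Omega$ into cells. One cell is $\Omega\cap\{-1<z<z_1\}$, and the others are horizontal slices of $\xi$-length one. Each has volume $\simeq\lambda^2$. On each cell, symmetric fields that vanish on the wall satisfy
$$\lambda^{-1}|v|_{L_2}+\lambda^{-1/2}|v|_{L_2(\Gamma)}+|\nabla v|_{L_2}\le C|Dv|_{L_2}. \tag{5.5}$$
Below $z_1$, these are the inequalities of Korn and Poincaré and the trace inequality on uniformly Lipschitz domains. Above $z_1$ we have $r\simeq1$, and we apply their planar versions to the meridian section rescaled by $\lambda$. That section is uniformly Lipschitz by (4.3). The remaining entry $v^r/r$ of $\nabla v$ is also an entry of $Dv$.

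Normalize the data norm in (5.3) to be one. On each cell, $|\lambda\mathbf f|_{L_2}+|\lambda^{1/2}\mathbf j|_{L_2(\Gamma)}\le C\theta$, and $\theta$ decays exponentially at both ends. By (5.5) and the Lax–Milgram lemma there is a symmetric weak solution with $\nabla v\in L_2$. Averaging over rotations and reflections shows that nonsymmetric test fields are allowed as well. The flux is independent of $z$, and it vanishes because $v$ is square integrable in the lower part of the tube.

To prove (5.4), write $rv^z=\psi_r$ and $rv^r=-\psi_z$. As the flux is zero, we may take $\psi=0$ on the axis, on $\Gamma$ and on the wall. The inequalities of Hardy and Poincaré give, on every horizontal section,
$$|\psi/r^2|_{L_2}+\lambda^{-1}|\psi/r|_{L_2}\le C|v^z|_{L_2}.$$
Hence $|\nabla(\psi e_r/r)|_{L_2}\le C|v|_{L_2}$ on each section.

The field with stream function $\eta^2\psi$ is
$$\varphi=\eta^2v-(\eta^2)_z\,\psi e_r/r .$$
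It is solenoidal, vanishes on the wall, equals $\eta^2v$ on $\Gamma$, and decays exponentially. So it is an allowed test field. We have $\lambda|\eta_z|+\lambda^2|\eta_{zz}|\le C\gamma\eta$. With (5.5) this gives
$$|\eta^{-1}\nabla\varphi-\eta\nabla v|_{L_2}\le C\gamma|\eta\nabla v|_{L_2}.$$
Testing with $\varphi$ and using (5.5) again yields (5.4), if $\gamma$ is small.

Now take $\xi_0$ in a given cell. By (4.4) the right side of (5.4) is at most $C\theta(\xi_0)$. Thus $|\nabla v|_{L_2}\le C\theta$ on each cell. By symmetry, a ball of radius $\simeq\lambda$ carries at most a fraction $C\lambda$ of the Dirichlet integral of the cells it meets, and likewise for $|v|^2$. The rescaled $H^1$-norm of $v$ on such a ball is therefore at most $C\theta$. Now (5.2) gives (5.3). ∎

The second linear problem concerns the interface. For admissible $\omega$ put
$$f=\frac{d^{3/2}\,r\,x}{h^3\sqrt{2g}},\qquad\beta=b^{-2}\Big(1-\frac{d^3}{h^3}\Big),\qquad c=\mathrm{Bo}\,\beta\,\frac{\phi(\omega)-\phi(\omega_0)}{\omega-\omega_0}.$$
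Then $\beta\simeq x/h$ and $0\le1-\beta\le Cd/h$. With $\varsigma=\sqrt{1-\omega^2}\simeq x/\sqrt h$ and $\varsigma_0=\sqrt{1-\omega_0^2}\simeq\sqrt x$, the difference quotient in $c$ equals
$$\frac1\varsigma+\frac{\omega_0(\omega+\omega_0)}{\varsigma\varsigma_0(\varsigma+\varsigma_0)} .$$
Consequently
$$f\simeq r\,d^{3/2}h^{-5/2},\qquad f=\mathcal O(d^{3/2}h^{-5/2}),\qquad0\le c=\mathcal O(x^{-1}h^{-1/2}). \tag{5.6}$$

**Proposition 5.2.** *Let $|a|\le1$, and let $S$ be continuous for $r<1$ with*
$$|S|\le V_0:=d^{3/2}h^{-5/2}+d\,h^{-1}x^{-1/2}.$$
*Then there is a unique pair $(y,s)\in C^1[0,1]\times\mathbb R$ such that*
$$-\mathcal Ly+cy=sf+S,\qquad y(0)=y(1)=0,\qquad y'(1)=-a .$$
*It satisfies $|s|\le C$, $|y|\le Crxd/h$ and $|y'|\le Cd/h$.*

*Proof.* First drop $sf$ and the condition on $y'(1)$. Since $0\le c\le Cx^{-3/2}$, Hardy's inequality and the Lax–Milgram lemma give a unique solution $y_S$. The maximum principle gives $|y_S|\le\mathcal G|S|$. We have
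$$\int_0^1xV_0\le Cd,\qquad\int_x^1V_0\le Cd/h.$$
So (2.5) yields $|y_S|\le Crxd/h$, and then $|cy_S|\le Cd\,h^{-3/2}\le CV_0$. Applying (2.5) to $y_S=\mathcal G(S-cy_S)$ gives $|y_S'|\le Cd/h$.

The same estimates hold for $y_f$. By (2.4),
$$-y_f'(1)=\int_0^1r^2(f-cy_f)=\int_0^1r^2f+O(\sqrt d)\simeq1 .$$
Hence exactly one $s$ makes $y=sy_f+y_S$ satisfy $y'(1)=-a$, and $|s|\le C$. ∎

## 6. Existence and Uniqueness

**Theorem 6.1.** *Let $\mathrm{Bo},\mathrm{La}\ge0$. There are $K_0,d_0>0$ with the following properties.*

**(i) Existence.** *For every $d\in(0,d_0]$ there is a finger with capillary number $\mathrm{Ca}(d)\simeq d^{3/2}$, and $\mathrm{Ca}(d)$ is continuous in $d$. Its profile is $K_0$-admissible, $\Gamma\in C^{3+\alpha}$, $u\in C^{2+\alpha}(\overline\Omega)$, and $|u|\le K_0$. It converges exponentially to the uniform film as $z\to\infty$ and to a Poiseuille flow as $z\to-\infty$.*

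**(ii) Uniqueness.** *For every $K\ge K_0$ there is $d_K\in(0,d_0]$ such that any finger with $0<d,\mathrm{Ca}\le d_K$, a $K$-admissible profile and $|u|\le K$ is the finger in* (i)*. In particular, $\mathrm{Ca}=\mathrm{Ca}(d)$.*

**(iii) Asymptotics.** *With $\delta=(3\,\mathrm{Ca}(d))^{1/3}$,*
$$d=\frac Pk\,\delta^2\big(1+O(\delta)\big),\qquad\omega=\omega_0+O(d),\qquad g=\delta^2\,Y(x/d)\big(1+O(\sqrt h)\big).$$
*If $\mathrm{Bo}=0$, the curvature at the tip satisfies $b\,\kappa(0)=2+2P_1\delta^2+O(\delta^3|\log\delta|)$.*

Part (ii) assumes no relation between $d$ and $\mathrm{Ca}$. By the intermediate value theorem, $\mathrm{Ca}(d)$ takes all small positive values. Since $h_\infty=Rd/b$ and the scaled velocity gradient is uniformly bounded at the tip, we obtain the following result in physical variables.

**Corollary 6.2.** *Fix $R,\mu,\sigma>0$ and $\rho,\mathsf g\ge0$. For every sufficiently small $U>0$, problem (1.1) has a finger with*
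$$h_\infty=\frac Pk\,R\,(3\,\mathrm{Ca})^{2/3}\big(1+O(\mathrm{Ca}^{1/3})\big).$$
*If $\mathsf g=0$, the gas pressure exceeds the liquid pressure at the tip by*
$$\frac{2\sigma}R\Big(1+P_1(3\,\mathrm{Ca})^{2/3}+O(\mathrm{Ca}\,|\log\mathrm{Ca}|)\Big).$$

## 7. Proof of the Main Result

This section proves parts (i) and (ii).

**Step 1.** We solve the flow problem under a given surface.

**Proposition 7.1.** *Let $\omega$ be $K$-admissible, $|Q|\le2Kd$, and $0\le\mathrm{Re}\le\mathrm{Re}_0(K)$. Then (2.1) has a symmetric solution with flux $Q$ and $\|u\|_{2,1}\le C$, which tends exponentially to parallel flows at both ends. Any symmetric solution with flux $Q$, bounded gradient and $|u|\le K$ coincides with it.*

*Its normal stress satisfies $\Sigma'=0$ at $r=0$ and, as a function of $(\omega,Q/d,\mathrm{Re})$,*
$$\Sigma'=G(h)\phi(\omega)+\mathcal O(h^{-2})\quad(x\le\tfrac14),\qquad\Sigma'=\mathcal O(1)\quad(x\ge\tfrac18). \tag{7.1}$$

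*Proof. Approximate solution.* Let $\Psi(r,h)=\int_{b-h}^rw\,\varrho\,d\varrho$ be the stream function of the annular flow. Then $\Psi/h$ is smooth in the bounded variables $(\hat r,h,d,Q/h)$. Let $1+G_-(b^2-r^2)/4$ be the Poiseuille profile with flux $Q$.

Choose a stream function $\psi_1$ of a smooth flow, affine in $Q$ and independent of $\omega$, such that:

- $\psi_1=Q$ and $\partial_r\psi_1=b$ on the wall;
- $\psi_1=0$ on $\{r\le7/8,\ z\ge-1/2\}$;
- $\psi_1$ is the Poiseuille stream function for $z\le-1$.

Define $(u^a,p^a)$ by
$$\psi^a=\chi\,\Psi(r,h(z))+(1-\chi)\psi_1,\qquad \nabla p^a=-\big(\chi\,G(h(z))+(1-\chi)G_-\big)e_z .$$
Then $u^a$ is solenoidal, tangent to $\Gamma$, and equal to $e_z$ on the wall. It has flux $Q$, and $\|u^a\|_{2,1}\le C$.

Let $\mathbf f^a$ and $\mathbf j^a$ be its residuals in the momentum equation and in the tangential stress condition. They vanish for $z\le-1$ and are bounded in the respective Hölder norms in the middle region. Where $x\le1/4$, consider
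$$h^2\mathbf f^a,\qquad h\,\mathbf j^a,\qquad h\,\nu\cdot Du^a\nu,$$
together with $h\,d/dz$ of the last two. By the chain rule, their cylindrical components are smooth functions of $(\hat r,h,d,Q/h,\mathrm{Re},J)$. These functions vanish at $J=0$, since the annular flow is an exact solution with no normal strain. By (4.3),
$$\|\mathbf f^a\|_{0,\theta/\lambda^2}+\|\mathbf j^a\|_{1,\theta/\lambda}+\|\nu\cdot Du^a\nu\|_{1,\theta/\lambda}\le C. \tag{7.2}$$

*Correction.* The pair $(v,q)=(u-u^a,p-p^a)$ must solve (5.1) with
$$\mathbf f=-\mathbf f^a-\mathrm{Re}\,(u^a\cdot\nabla v+v\cdot\nabla u^a+v\cdot\nabla v),\qquad\mathbf j=-\mathbf j^a .$$
Since $\theta,\lambda\le C$, the bracket is a bounded linear plus a bounded quadratic map from $\|\cdot\|_{2,\theta}$ to $\|\cdot\|_{0,\theta/\lambda^2}$. For small $\mathrm{Re}$, Proposition 5.1 and the contraction principle give a solution with
$$\|v\|_{2,\theta}+\|\nabla q\|_{0,\theta/\lambda^2}\le C. \tag{7.3}$$

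We have $\Sigma=-p^a-q+2\nu\cdot D(u^a+v)\nu$. So (7.2) and (7.3) bound $d\Sigma/dz-G(h)$ by $C\theta/h^2$ in the rescaled $C^\alpha$-norm, for $x\le1/4$. Multiplying by $\zeta'=\phi(\omega)=\mathcal O(1/\theta)$ gives the first bound in (7.1). For $x\ge1/8$, the function $\Sigma$ is axisymmetric and bounded in $C^{1+\alpha}$ modulo constants. This gives the second bound and $\Sigma'(0)=0$.

*Lipschitz dependence.* Take two sets of data at small distance $\varepsilon$. Pull the second correction back to $\Omega_1$ by
$$\hat v=\det(\nabla\Xi)(\nabla\Xi)^{-1}\,v_2\circ\Xi,\qquad\hat q=q_2\circ\Xi .$$
This transformation preserves the divergence constraint, the flux, and the homogeneous conditions on the velocity. By Lemma 4.2 and (7.3), it changes the momentum equation and the tangential stress by at most $C\varepsilon$ in the data norm of (5.3). Only the gradient of the pressure enters these expressions.

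The quantities in (7.2) also differ by at most $C\varepsilon$ in their norms. Indeed, where $x\le1/4$ the map $\Xi$ preserves $\hat r$ and $h$, we have $J=\mathcal O(\theta)$, and the smooth functions above vanish at $J=0$ for all values of the parameters. In the middle region we use the Lipschitz dependence of $\zeta$ in $C^{3+\alpha}$. Similarly, $\|u_2^a\circ\Xi-u_1^a\|_{2,1}\le C\varepsilon$. Therefore (5.3) gives
$$\|\hat v-v_1\|_{2,\theta}+\|\nabla(\hat q-q_1)\|_{0,\theta/\lambda^2}\le C\varepsilon+C\,\mathrm{Re}_0\,\|\hat v-v_1\|_{2,\theta}.$$
We absorb the last term. Since $\Xi$ preserves $r$, the Lipschitz bounds in (7.1) follow.

*Uniqueness.* Let $\bar u$ be another solution as in the statement. Then $v=\bar u-u$ solves (5.1) with zero flux, $\mathbf j=0$ and $\mathbf f=-\mathrm{Re}\,(\bar u\cdot\nabla v+v\cdot\nabla u)$. By (5.4) and (5.5), $|\eta\nabla v|_{L_2}\le C\,\mathrm{Re}\,|\eta\nabla v|_{L_2}$. Hence $v=0$. ∎

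**Step 2.** We separate the principal part of the interface equation. Define $t>0$ by
$$3\,\mathrm{Ca}=t\,d^{3/2},$$
and take $Q$ from (2.6). For $x\le1/4$,
$$\frac{m(d)}{m(h)}=\frac{d^3}{h^3}\big(1+\mathcal O(x)\big),\qquad\frac{h^3}{3m(h)}=1+\mathcal O(h),\qquad\phi(\omega)=\frac{1+\mathcal O(x)}{\sqrt{2g}} .$$
Suppose Proposition 7.1 applies. Inserting (7.1) and (2.7) into (2.2) gives the equivalent equation
$$\mathcal L\omega=\mathrm{Bo}\,\beta\,\phi(\omega)-tf+E,\qquad E=E_0+tE_1,\quad E_i=\mathcal O(d^{3/2}h^{-2}). \tag{7.4}$$
For $x\ge1/8$ this form holds because $\mathrm{Ca}\,\Sigma'/t$, $f$ and $(b^{-2}-\beta)\phi(\omega)$ are each $\mathcal O(d^{3/2})$. All terms in (7.4) vanish at $r=0$.

Let $\mathbb K(K)$ be the set of pairs $(\omega,t)$ with $\omega$ $K$-admissible and $K^{-1}\le t\le K$. On this set $Q/d=1+O(\sqrt d)$ and $\mathrm{Re}=O(d^{3/2})$, and both are Lipschitz in $t$. So Proposition 7.1 applies, and $E=\mathcal O(d^{3/2}h^{-2})$ as a function of $(\omega,t)$. Every solution of (7.4) in $\mathbb K(K)$ gives a finger.

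**Step 3.** We define an iteration. Given $(\omega,t)\in\mathbb K(K)$, use Proposition 5.2 to solve for $(y,\tilde t)$:
$$-\mathcal Ly+cy=\tilde tf+S,\qquad y(0)=y(1)=0,\qquad y'(1)=-k,$$
where $S=\mathrm{Bo}(1-\beta)\phi(\omega_0)-E$. This is possible since $|S|\le Cd\,h^{-1}x^{-1/2}$. Put
$$\tilde\omega=\omega_0+y,\qquad\Phi(\omega,t)=(\tilde\omega,\tilde t).$$
Then $\tilde\omega$ satisfies (2.3), and $\mathcal L\tilde\omega$ vanishes at $r=0$. By the definition of $c$, the fixed points of $\Phi$ are exactly the solutions of (7.4).

For two inputs, $y_1-y_2$ solves the problem of Proposition 5.2 with coefficients $c_1,f_1$, with $a=0$, and with source
$$\tilde t_2(f_1-f_2)-(E_1-E_2)-(c_1-c_2)y_2 .$$
This source is bounded by $C\varepsilon V_0$. Hence
$$\tilde t=\mathcal O(1),\qquad y=\mathcal O(xd/h),\qquad cy=\mathcal O(d\,h^{-3/2}),\qquad|y|\le Crd. \tag{7.5}$$

By (2.4), $k=\int_0^1r^2(\tilde tf+S-cy)$. Also $\int_0^1(1-r^2)f=\mathcal O(d)$. Writing $\hat f=f/\int_0^1f$, we obtain
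$$\tilde t\int_0^1f=k+\mathcal O(\sqrt d),\qquad\mathcal L\tilde\omega=\mathrm{Bo}\,\beta\,\phi(\omega_0)-k\hat f+\mathcal O(d\,h^{-3/2}). \tag{7.6}$$

Let $\mathcal VF(x)=\int_0^x(x-\bar x)F(\bar x)\,d\bar x$. By (5.6), $\mathcal V\hat f\simeq x^2/h$. We compare $\tilde g=1-\tilde\omega$ with $(g_0/x)\mathcal V\hat f$ in two ways.

First, (7.6) and (2.4) give $\tilde g''=k\hat f+\mathcal O(h^{-1/2})$. Integrating twice from $x=0$,
$$\tilde g=k\,\mathcal V\hat f+\mathcal O(x^2h^{-1/2}).$$
As $g_0/x=k+O(\sqrt x)$, the relative error in the comparison is at most $C\sqrt h$.

Second,
$$\tilde g=g_0+\mathcal O(xd/h),\qquad\mathcal V\hat f=x-\int_0^1\min(x,\bar x)\hat f\,d\bar x=x+\mathcal O(xd/h).$$
So the relative error is also at most $Cd/x$. Both estimates include Lipschitz bounds. Since $\min(\sqrt h,d/x)\le2d^{1/3}$,
$$\tilde g=\frac{g_0}x\,\mathcal V\hat f\cdot(1+e),\qquad\sup|e|\le Cd^{1/3},\quad\sup|e_1-e_2|\le Cd^{1/3}\varepsilon. \tag{7.7}$$

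**Step 4.** We show that $\Phi$ contracts. Hilbert's projective distance between positive functions is
$$[g_1:g_2]=\sup\log(g_1/g_2)-\inf\log(g_1/g_2).$$
It ignores constant factors, and the positive operator $\mathcal V$ does not increase it. Since $f_1/f_2=(g_2/g_1)^{1/2}$, (7.7) gives
$$[\tilde g_1:\tilde g_2]\le\tfrac12[g_1:g_2]+Cd^{1/3}\varepsilon. \tag{7.8}$$

Let $\tilde\varepsilon$ be the distance between the images. By (7.6) and (4.1),
$$\tilde\varepsilon\le C|g_1/g_2-1|_1+Cd^{1/4}\varepsilon .$$
Both $g_i$ equal $1$ on the axis, so $\sup|g_1/g_2-1|\le C[g_1:g_2]$. By (4.2), $x|(g_1/g_2)'|\le C\varepsilon$. Interpolation with $\alpha=1/2$ gives
$$|g_1/g_2-1|_1\le C[g_1:g_2]+C[g_1:g_2]^{1/2}\varepsilon^{1/2}.$$
Hence $\tilde\varepsilon\le C_1[g_1:g_2]+\varepsilon/4$ for some $C_1=C_1(K)$. Together with (7.8), for small $d$,
$$4C_1[\tilde g_1:\tilde g_2]+\tilde\varepsilon\le\tfrac34\big(4C_1[g_1:g_2]+\varepsilon\big). \tag{7.9}$$
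The metric on the right is equivalent to $\varepsilon$ on $\mathbb K(K)$. In particular, $\Phi$ has at most one fixed point there.

**Step 5.** We find an invariant set. Put $g_*=x^2/h$ and $f_*=r\,d^{3/2}h^{-5/2}$. There is $C_0$, depending only on $\mathrm{Bo}$, with $[(g_0/x)\mathcal Vf_*:g_*]\le C_0$. Set $\Lambda=2C_0+2$ and
$$\mathbb M=\{(\omega,t)\in\mathbb K(K):\ [g:g_*]\le\Lambda\}.$$
This set is closed. For large $K$ it contains the pair given by $g=x-\chi(x)\,xd/h$ and $t=1$.

On $\mathbb M$, (7.7) gives
$$[\tilde g:g_*]\le\Lambda/2+C_0+Cd^{1/3}\le\Lambda .$$
Evaluating on the axis, we see that $g/g_*$ and $\tilde g/g_*$ take values in $[e^{-\Lambda},2e^\Lambda]$.

Let $C_\Lambda$ denote constants that are independent of $K$. By the remark after (4.2), $x|(g/g_*)'|\le C_\Lambda K$. Interpolation gives $|\hat f|_W\le C_\Lambda K^{1/2}$. For $d$ small depending on $K$, (7.5) and (7.6) now yield
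$$|\mathcal L\tilde\omega|_W\le C_\Lambda K^{1/2},\qquad C_\Lambda^{-1}\le\tilde t\le C_\Lambda,\qquad\tilde\omega\ge\tfrac12\omega_0'(0)\,r .$$
We fix $K$ large and then $d_0$ small, so that $\Phi(\mathbb M)\subset\mathbb M$. By (7.9), $\Phi$ has a fixed point in $\mathbb M$. Choose $K_0\ge K$ to exceed the bound on $|u|$ in Proposition 7.1. This proves (i), apart from continuity.

**Step 6.** Consider a finger as in (ii). The bound $|u|\le K$ gives $|Q|\le KA(d)\le2Kd$. Also $\mathrm{Re}\le\mathrm{Re}_0$ if $d_K$ is small. So its velocity is that of Proposition 7.1, and (7.4) holds with some $t>0$.

For $x\le d$ we have $f-E_1\simeq1/d$ and $g''=t(f-E_1)+O(d^{-1/2})$. Integrate twice, and use that $g\simeq d$ at $x=d$. This gives $t\simeq1$. Hence $(\omega,t)$ is a fixed point of $\Phi$ in $\mathbb K(K')$, with $K'\ge K$ depending only on $K$. Step 4, applied with $K'$, proves (ii).

Finally, decrease $d_0$ so that (ii) with $K=K_0$ applies to all the fingers constructed. Let $d_n\to d\in(0,d_0]$. By (4.3), (7.3) and the Arzelà–Ascoli theorem, every subsequence of the corresponding fingers has a locally convergent subsequence. The exponential decay is uniform, so the limit is a finger of thickness $d$. It satisfies the hypotheses of (ii). Therefore $\mathrm{Ca}(d_n)\to\mathrm{Ca}(d)$. ∎

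## 8. The Film Thickness

It remains to prove Theorem 6.1(iii). At the fixed point, (7.5) gives $\omega=\omega_0+O(d)$. We have $\delta^3=td^{3/2}$, so $\delta^2\simeq d$.

Put $X=x/d$ and write $g=\delta^2\hat Y(X)$. Then $\hat Y\simeq X^2/(1+X)$ on $(0,1/d]$, and
$$tf=\frac{\delta^2}{d^2}\,\frac{r\,X}{(1+X)^3\sqrt{2\hat Y}}. \tag{8.1}$$
By (7.4), $g=t\,\mathcal Vf+O(x^2h^{-1/2})$. With (8.1), this gives
$$|\log(\hat Y/\mathcal K\hat Y)|\le C\sqrt h .$$

Let $\Theta(X)$ be the supremum of $|\log(\hat Y/Y)|$ over $(0,X]$, which is finite. The value of $\mathcal K\hat Y$ at $X$ depends only on $\hat Y$ on that interval, and $h$ increases with $X$. Hence $\Theta\le\frac12\Theta+C\sqrt h$. It follows that $\hat Y=Y(1+O(\sqrt h))$, which is the stated formula for $g$.

Now (8.1) becomes
$$tf=\frac{\delta^2}{d^2}\,Y''(X)\Big(1+O\big(\sqrt{d(1+X)}\big)\Big). \tag{8.2}$$
Recall that $Y''\simeq(1+X)^{-5/2}$. Integrating (8.2) and using (7.6), we find
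$$k+O(\sqrt d)=t\int_0^1f\,dx=\frac{\delta^2}d\big(P+O(\sqrt d)\big).$$
This is the thickness law.

Let $\mathrm{Bo}=0$. By (2.3) and (2.4), $\kappa(1)=1$ and $\int_0^1r^2\mathcal L\omega\,dr=-1$. Since $\kappa'=\mathcal L\omega$,
$$\kappa(0)=2-\int_0^1(1-r^2)\mathcal L\omega\,dr=2+\int_0^1(2x-x^2)(tf-E)\,dx .$$
By (8.2) and the bound on $E$ in (7.4),
$$\kappa(0)=2+2\delta^2\int_0^\infty XY''\,dX+O(d^{3/2}|\log d|).$$
The integral equals $P_1-P$. Multiplying by $b=1+P\delta^2+O(\delta^3)$ gives the formula for the tip curvature. ∎

**Remark.** The relative error $O(\mathrm{Ca}^{1/3})$ has the same order as the formal gravity correction in [18]. Uniqueness has been proved only for admissible profiles and a given film thickness. Some restriction on the profile is to be expected, since with gravity lubrication theory predicts further, nonmonotone films [15]. We have not treated dynamical stability or the rear meniscus of a bubble of finite length.
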